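\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Schauder bases of exponentials]{Schauder bases of exponentials, invariant Muckenhoupt weights, and Young's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a set of complex numbers and let $1<p<\infty$. We prove that the exponentials $e^{i\lambda t}$, $\lambda\in\Lambda$, can be arranged into a Schauder basis of $L^p[-\pi,\pi]$ if and only if the generating function of $\Lambda$ satisfies a single inequality. For $p=2$ and real $\Lambda$ it amounts to separation together with one half of the Muckenhoupt condition in Pavlov's description of Riesz bases. The criterion produces a Schauder basis of exponentials in $L^2[-\pi,\pi]$ that is not a Riesz basis, which answers a question of R.~M.~Young. It also shows that Kadec's $1/4$ theorem has no analogue for $p>2$.
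\end{abstract}

\maketitle

\section{Introduction}

A sequence $\{x_n\}_{n\ge1}$ in a Banach space is a Schauder basis if every vector has a unique expansion $\sum c_nx_n$ converging in norm. In a Hilbert space, the image of an orthonormal basis under an isomorphism is called a Riesz basis. For $\Lambda\subset\C$ consider the system
$$
\E(\Lambda)=\{e_\lambda\}_{\lambda\in\Lambda},\qquad e_\lambda(t)=e^{i\lambda t},
$$
in the space $L^p=L^p[-\pi,\pi]$. Throughout, $1<p<\infty$ and $1/p+1/q=1$. Put $\hat\psi(z)=\int\psi(t)e^{izt}\,dt$, and let $\F_q$ be the space of entire functions $\hat\psi$, $\psi\in L^q[-\pi,\pi]$, with the norm $\|\hat\psi\|=\|\psi\|_q$. Thus $\F_2$ is the Paley--Wiener space. We call an entire function $G\not\equiv0$ a \emph{generating function} of $\Lambda$ if its zero set is $\Lambda$ and $G/(\cdot-\lambda)\in\F_q$ for some $\lambda\in\Lambda$. The basic problem of nonharmonic Fourier analysis is to decide, in terms of $\Lambda$ or $G$, whether $\E(\Lambda)$ is a basis.

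\medskip

For Riesz bases the answer is classical. Kadec \cite{Kadec} proved that real $\lambda_n$ with $\sup_{n\in\Z}|\lambda_n-n|<1/4$ give a Riesz basis of $L^2$. Pavlov \cite{Pavlov} proved that a real set $\Lambda$ gives a Riesz basis exactly when it is separated and has a real generating function of exponential type $\pi$, with simple zeros, such that $|G(x+i)|^2$ is a Muckenhoupt $A_2$ weight. Complex frequencies were treated by Hru\v s\v c\"ev, Nikol'skii and Pavlov \cite{HNP}, and in full generality by Minkin \cite{Minkin}. Related results concern interpolation in other Paley--Wiener spaces \cite{LS} and summation methods under the $A_2$ condition \cite{BL}.

Much less is known about Schauder bases. Young's book \cite{Young} asks whether $L^2$ has a basis of exponentials that is not a Riesz basis. The natural candidates, the classical borderline examples for Kadec's theorem, are not bases at all, see \cite{Young84}. For $p\ne2$ there are sufficient conditions, and complete answers for special sequences such as $n+\beta\operatorname{sign}n$; see Moiseev \cite{Moiseev} and Sedletskii \cite{Sed}. We know of no earlier general criterion for any value of $p$.

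\medskip

Given a generating function $G$ and numbers $a\in\R$, $r\ge1$, define the function $s_{a,r}\in L^1(\R)\cap L^q(\R)$ and the number $m(a,r)>0$ by
$$
\hat s_{a,r}(\xi)=\frac{r\,G(\xi)}{\xi-a+ir},\quad \xi\in\R,\qquad m(a,r)=\|s_{a,r}\|_{q}.
$$
We always write $z=x+iy$, and we put
$$
r_z=1+|y|,\qquad \delta(z)=\min\{1,\ \dist(z,\Lambda)/r_z\}.
$$
The following theorem describes all Schauder bases of exponentials.

\begin{Thm}\label{t1}
Let $1<p<\infty$ and $\Lambda\subset\C$. The following are equivalent:
\begin{itemize}
\item[$(a)$] some enumeration of $\E(\Lambda)$ is a Schauder basis of $L^p$;
\item[$(b)$] $\Lambda$ can be enumerated so that $|\lambda_1|\le|\lambda_2|\le\dots$, and every such enumeration gives a Schauder basis of $L^p$;
\item[$(c)$] $\Lambda$ has a generating function $G$ such that, for some constant $C$,
\begin{equation}\label{main}
\delta(z)\,m(x,r_z)\le C\,r_z^{1/p}e^{-\pi|y|}\,|G(z)|,\qquad z\in\C.
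\end{equation}
\end{itemize}
\end{Thm}

For $p=2$ and a real separated set $\Lambda$, inequality \eqref{main} takes the form
\begin{equation}\label{ainf}
P\bigl[|G|^2\bigr](z)\le C\exp P\bigl[\log|G|^2\bigr](z),\qquad \Im z\ge1,
\end{equation}
where $P$ is the Poisson integral; see Corollary \ref{c1}. This is the invariant $A_\infty$ condition studied by Treil, Volberg and Zheng \cite{TVZ}, restricted to large scales. A weight $w$ lies in $A_2$ exactly when both $w$ and $1/w$ are invariant $A_\infty$ weights. So Schauder bases need only one of the two inequalities required of Riesz bases.

\medskip

The idea of obtaining a Muckenhoupt-type condition by testing appears in Bessonov's work \cite{Bes} on an inverse spectral problem. He starts from operators that are compatible with multiplication by a Blaschke factor and obey uniform bounds along a chain of Paley--Wiener spaces. Testing them on a reproducing kernel and its derivatives, he bounds the averages of a weight and of its reciprocal by geometric means. This gives the $A_2$ condition, whose self-improvement then closes the argument.

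We work with the chain of partial sum projections of a basis. They commute with a rank-one perturbation of the operator of division by $\zeta-z$. Testing on the evaluation at $z$ gives the one-sided bound \eqref{main}. This bound is still self-improving, and the gain suffices to estimate the partial sums by a contour integral of the kind used by Levinson \cite{Levinson}. No theorem of \cite{Bes} is needed below. In operator terms \eqref{main} is a linear resolvent growth condition. Nikolski and Treil \cite{NT} showed that such a condition does not make a rank-one perturbation of a unitary operator similar to a normal one.

\medskip

We give two applications. The first solves Young's problem.

\begin{Thm}\label{t2}
For every $L>1/4$ there are real numbers $\lambda_n$, $n\in\Z$, with $|\lambda_n-n|<L$ such that the system $\{e^{i\lambda_nt}\}$, ordered by increasing $|\lambda_n|$, is a Schauder basis of $L^2[-\pi,\pi]$ but not a Riesz basis.
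\end{Thm}

The numbers $\lambda_n$ are given explicitly in \eqref{lambda}. By Kadec's theorem the constant $1/4$ cannot be lowered. By duality, every Paley--Wiener function is the norm sum of its Lagrange series with nodes $\lambda_n$, although $\sum\delta_{\lambda_n}$ is not a sampling measure.

\medskip

The second application shows that for $p>2$ the basis property of the trigonometric system is destroyed by uniformly small, even decaying, changes of frequencies.

\begin{Thm}\label{t3}
Let $2<p<\infty$, $0\le\alpha<\frac12-\frac1p$, and $\eps>0$. There are real numbers $\lambda_n$, $n\in\Z$, with $|\lambda_n-n|\le\eps(1+|n|)^{-\alpha}$ such that no enumeration of $\{e^{i\lambda_nt}\}$ is a Schauder basis of $L^p[-\pi,\pi]$.
\end{Thm}

\section{A reverse inequality and its self-improvement}\label{s2}

Let $G$ be a generating function and put $h(z)=e^{i\pi z}G(z)$. In this section and the next, $C$, $c$, $\eps$ are positive constants that may depend on $p$ and $G$ and may change from line to line. We write $A\asymp B$ if $cB\le A\le CB$.

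The function $g_{a,r}(t)=re^{-(r+ia)t}\mathbf 1_{t>0}$ has the transform $ir/(\xi-a+ir)$. Hence, if $G=(\cdot-\lambda)\hat\psi$, then $s_{a,r}=r\psi-i(a-ir-\lambda)\,\psi*g_{a,r}$. In particular, $s_{a,r}$ vanishes on $(-\infty,-\pi)$, is a multiple of $e^{-(r+ia)t}$ on $(\pi,\infty)$, and
\begin{equation}\label{laplace}
\frac{r\,h(z)}{z-a+ir}=\int_0^\infty s_{a,r}(t-\pi)e^{izt}\,dt,\qquad \Im z\ge0.
\end{equation}
For $u\in\C$ and $v\in\C\setminus\R$ we have
\begin{equation}\label{mult}
\frac{\xi-u}{\xi-v}=\hat\mu(\xi)\quad\text{for a measure $\mu$ with}\quad\|\mu\|\le1+\frac{|u-v|}{|\Im v|}.
\end{equation}
It follows that $m(a,r)\asymp m(a',r')$ whenever $r\asymp r'$ and $|a-a'|\le Cr$. We use this without comment. We also need Hardy's inequality in the form
\begin{equation}\label{hardy}
\sum_{j\ge0}\Bigl(2^{j(1-1/\sigma)}\int_0^\infty|g(t)|e^{-2^{j-1}t}\,dt\Bigr)^\sigma\le C_\sigma\int_0^\infty|g|^\sigma dt,\qquad1<\sigma<\infty.
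\end{equation}
To check it, apply H\"older's inequality on the intervals $[2^{-l},2^{1-l}]$, $l\in\Z$, and then Young's convolution inequality for sequences.

\medskip

The aim of this section is the estimate on which sufficiency in Theorem \ref{t1} rests.

\begin{Prop}\label{p1}
Assume that
\begin{equation}\label{rev}
m(b,\rho)\le C\rho^{1/p}\max_{|z-b-i\rho|\le\rho/2}|h(z)|,\qquad b\in\R,\quad\rho\ge1.
\end{equation}
Let $a\in\R$, let $\mu_k$ be complex measures on $\R$ with $\|\mu_k\|\le1$, and put $u_k=\mu_k*s_{a,2^k}/m(a,2^k)$ for $k\ge0$. Then for all finite sequences $\{c_k\}$
$$
\Bigl\|\sum c_ku_k\Bigr\|_q^q\le C\sum|c_k|^q,
$$
where $C$ does not depend on $a$ or on the measures $\mu_k$.
\end{Prop}

Two lemmas precede the proof. Both assume \eqref{rev}, and their constants do not depend on $a$. We abbreviate $s_k=s_{a,2^k}$ and $m_k=m(a,2^k)$.

\begin{Lem}\label{l1}
For all $j,k\ge0$ we have $\min\{1,2^{k-j}\}\,m_j\le C2^{-\eps|j-k|}m_k$.
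\end{Lem}

\begin{proof}
If $|z-a-i2^j|\le2^{j-1}$, then $|z-a+i2^k|\le3\max\{2^j,2^k\}$. So \eqref{rev} and \eqref{laplace} give
$$
\min\{1,2^{k-j}\}\,m_j\le C2^{j/p}\int_0^\infty|s_k(t-\pi)|e^{-2^{j-1}t}\,dt.
$$
By \eqref{hardy} with $\sigma=q$, there is $C_0>1$ such that
$$
A_k:=\sum_{0\le j\le k}m_j^q\le C_0m_k^q,\qquad A_k':=\sum_{j\ge k}(2^{-j}m_j)^q\le C_0(2^{-k}m_k)^q.
$$
Hence $A_{k-1}\le\vartheta A_k$ and $A'_{k+1}\le\vartheta A'_k$ with $\vartheta=1-1/C_0$. For $j\le k$ we obtain $m_j^q\le A_j\le C_0\vartheta^{k-j}m_k^q$. For $j\ge k$ we obtain $(2^{-j}m_j)^q\le A_j'\le C_0\vartheta^{j-k}(2^{-k}m_k)^q$.
\end{proof}

For $q>2$ we also need to know that $|s_k|$ has small averages over intervals much longer than $2^{-k}$. Put $\omega_j=2^j\mathbf 1_{[0,2^{-j}]}$.

\begin{Lem}\label{l2}
If $q>2$ and $0\le j<k$, then $\bigl\|\omega_j*|s_k|\bigr\|_q\le C2^{-\eps(k-j)}m_k$.
\end{Lem}

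\begin{proof}
For $1\le\rho\le r$ put
$$
W(a,r,\rho)=\int_\R\frac{r^2\,m(b,\rho)^2}{(b-a)^2+r^2}\,\frac{db}{\rho}.
$$
Let $F(z)$ be the function in \eqref{laplace}. By \eqref{rev} and the subharmonicity of $|F|^2$,
$$
\frac{r^2\,m(b,\rho)^2}{(b-a)^2+r^2}\le C\rho^{2/p}\max_{|z-b-i\rho|\le\rho/2}|F|^2\le C\rho^{2/p-2}\iint_{|z-b-i\rho|<3\rho/4}|F|^2\,dx\,dy.
$$
Integrate in $b$ and use Plancherel's theorem on horizontal lines. Since $2/p-1=1-2/q$, we get
$$
W(a,r,\rho)\le C\rho^{1-2/q}\int_0^\infty|s_{a,r}(t-\pi)|^2e^{-\rho t/2}\,dt.
$$
Now \eqref{hardy} with $\sigma=q/2>1$ yields
\begin{equation}\label{wsum}
\sum_{0\le j\le k}W(a,2^k,2^j)^{q/2}\le Cm(a,2^k)^q.
\end{equation}
In particular, the sequence
$$
d_l=\sup_{a\in\R,\ j\ge0}\frac{W(a,2^{j+l},2^j)}{m(a,2^{j+l})^2},\qquad l\ge0,
$$
is bounded. For $r'\le r$ the semigroup property of the Poisson kernel gives
$$
\frac{r^2}{(\xi-a)^2+r^2}\le2\int_\R\frac{r^2}{(b-a)^2+r^2}\cdot\frac{r'^2}{(\xi-b)^2+r'^2}\,\frac{db}{r'}.
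$$
Take $r=2^k$, $r'=2^n$, multiply by $2^{-j}m(\xi,2^j)^2$, and integrate in $\xi$. The result is
\begin{equation}\label{wsub}
W(a,2^k,2^j)\le2d_{n-j}\,W(a,2^k,2^n),\qquad j\le n\le k.
\end{equation}
Thus $d_{l+l'}\le2d_ld_{l'}$. Moreover, raising \eqref{wsub} to the power $q/2$, summing over $n$, and using \eqref{wsum}, we get $(l+1)d_l^{q/2}\le C$. So the sequence $2d_l$ is submultiplicative and tends to zero. Therefore $d_l\le C2^{-\eps l}$.

Now let $r=2^k$ and $\rho=2^j\le r/2$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
$$
(\omega_j*|s_k|)(t)^2\le C\rho\int_0^\infty|s_k(t-\tau)|^2e^{-2\rho\tau}d\tau\le C\int_\R|(s_k*g_{b,\rho})(t)|^2\,\frac{db}\rho.
$$
Expansion in partial fractions shows that
$$
s_k*g_{b,\rho}=i\,\frac{r\,s_{b,\rho}-\rho\,s_k}{b-a+i(r-\rho)}.
$$
Minkowski's inequality in $L^{q/2}(\R)$ then gives
$$
\bigl\|\omega_j*|s_k|\bigr\|_q^2\le C\int_\R\frac{r^2m(b,\rho)^2+\rho^2m_k^2}{(b-a)^2+r^2}\,\frac{db}\rho\le C\bigl(d_{k-j}+2^{j-k}\bigr)m_k^2,
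$$
and the lemma follows.
\end{proof}

\noindent{\bf Proof of Proposition \ref{p1}.}
Fix a smooth even function $\chi$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put $\xi'=\xi-a$ and define $\Phi_j$ by $\hat\Phi_j(\xi)=\chi(2^{-j}\xi')$. Let $\Delta_j$ be the Fourier multiplier with symbol $\chi_j$, where $\chi_0=\hat\Phi_0$ and $\chi_j=\hat\Phi_j-\hat\Phi_{j-1}$ for $j\ge1$. For $j\le k$ and for $j>k$, respectively, write
$$
\chi_j\hat s_k=\frac{2^k}{\xi'+i2^k}\cdot\frac{(\xi'+i2^j)\chi_j}{2^j}\cdot\hat s_j,\qquad
\chi_j\hat s_k=2^{k-j}\frac{\xi'}{\xi'+i2^k}\cdot\frac{(\xi'+i2^j)\chi_j}{\xi'}\cdot\hat s_j.
$$
All four fractions are transforms of measures of uniformly bounded variation. Thus $\|\Delta_js_k\|_q\le C\min\{1,2^{k-j}\}m_j$, and by Lemma \ref{l1}
\begin{equation}\label{lp}
\|\Delta_ju_k\|_q\le C2^{-\eps|j-k|}.
\end{equation}
If $q\le2$, the Littlewood--Paley inequality gives $\|u\|_q^q\le C\sum_j\|\Delta_ju\|_q^q$ for $u\in L^q(\R)$. The assertion then follows from \eqref{lp} and Young's inequality for sequences.

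Let $q>2$. We claim that
\begin{equation}\label{disj}
\int_\R|u_j|^{q-1}|u_k|\,dt\le C2^{-\eps(k-j)},\qquad j\le k.
\end{equation}
Since $\|u_k\|_q\le1$, we may assume $j<k$. Let $l$ be the integer part of $(j+k)/2$. By \eqref{lp}, $\|u_j-\Phi_l*u_j\|_q\le C2^{-\eps(l-j)}$. By Jensen's inequality, $|\Phi_l*u_j|^{q-1}\le C|\Phi_l|*|u_j|^{q-1}$. As $|\Phi_l|$ is even, H\"older's inequality bounds the integral in \eqref{disj} by
$$
C2^{-\eps(l-j)}+C\bigl\||\Phi_l|*|u_k|\bigr\|_q.
$$
We have $|\Phi_l(t)|\le C\sum_{\nu\in\Z}(1+\nu^2)^{-1}\omega_l(t-\nu2^{-l})$ and $|u_k|\le|\mu_k|*|s_k|/m_k$. So Lemma \ref{l2} bounds the last norm by $C2^{-\eps(k-l)}$, which proves \eqref{disj}.

Fix an integer $n\ge q$. For $k_1\le\dots\le k_n$ write
$$
\prod_{\nu=1}^n|u_{k_\nu}|^q=\bigl(|u_{k_1}|^{q-1}|u_{k_n}|\bigr)\bigl(|u_{k_1}||u_{k_n}|^{q-1}\bigr)\prod_{1<\nu<n}|u_{k_\nu}|^q.
$$
H\"older's inequality with $n$ equal exponents and \eqref{disj} give $\int\prod_\nu|u_{k_\nu}|^{q/n}\le C2^{-\eps(k_n-k_1)}$. Since $q/n\le1$, we conclude that
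$$
\Bigl\|\sum c_ku_k\Bigr\|_q^q\le\int\Bigl(\sum|c_ku_k|^{q/n}\Bigr)^n\le C\sum_{k_1\le\dots\le k_n}2^{-\eps(k_n-k_1)}\sum_{\nu=1}^n|c_{k_\nu}|^q.
$$
When $k_\nu$ is fixed, there are at most $(2l+1)^n$ tuples with $k_n-k_1=l$. Hence the right-hand side is at most $C\sum|c_k|^q$. \qed

\section{Proof of Theorem \ref{t1}}\label{s3}

\subsection{Preliminaries on bases and rank-one operators.}
An operator that is diagonal in a conditional basis can have norm much larger than its eigenvalues. The next lemma shows that such an excess cannot come from a single rank-one term.

\begin{Lem}\label{l3}
Let $\{x_n\}_{n\ge1}$ be a Schauder basis of a Banach space $X$ whose partial sum projections satisfy $\|Q_N\|\le\kappa$. Let $B$ be a bounded operator on $X$, let $g\in X$ and $\ell\in X^*$, and suppose that $R=B-\ell(\cdot)g$ satisfies $Rx_n=\rho_nx_n$ for all $n$. Then
$$
\|g\|\,\|\ell\|\le4\kappa(\kappa+1)\bigl(\|B\|+\sup\nolimits_n|\rho_n|\bigr).
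$$
\end{Lem}

\begin{proof}
Assume $g\ne0$ and put $Q_0=0$. Let $N$ be the least index with $\|Q_Ng\|>\|g\|/2$, and put $Q'=I-Q_{N-1}$. Then $\|Q'g\|\ge\|g\|/2$. Since $R$ is diagonal, we have $Q_NRQ'=\rho_N(Q_N-Q_{N-1})$ and $Q'RQ_{N-1}=0$. Hence
\begin{align*}
\|Q_Ng\|\,\|\ell\circ Q'\|&=\|Q_N(B-R)Q'\|\le\kappa(\kappa+1)\|B\|+2\kappa|\rho_N|,\\
\|Q'g\|\,\|\ell\circ Q_{N-1}\|&=\|Q'(B-R)Q_{N-1}\|\le\kappa(\kappa+1)\|B\|.
\end{align*}
Add these inequalities and use $\ell=\ell\circ Q'+\ell\circ Q_{N-1}$.
\end{proof}

\subsection{Preliminaries on generating functions.}
We identify $\F_q$ with the dual of $L^p$ by $\langle\phi,\hat\psi\rangle=\int\phi\psi\,dt$. Then
\begin{equation}\label{ez}
\langle e_z,f\rangle=f(z),\qquad\|e_z\|_p\asymp r_z^{-1/p}e^{\pi|y|}.
\end{equation}
For $z\in\C$ and $f\in\F_q$ put
$$
U_z^\pm(\zeta)=e^{\mp i\pi(\zeta-z)},\qquad(B_z^\pm f)(\zeta)=\frac{f(\zeta)-f(z)U_z^\pm(\zeta)}{\zeta-z}.
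$$
If $f=\hat\psi$, then $B_z^\pm f$ is the transform of the function $\tau\mapsto i\int_\tau^{\pm\pi}e^{iz(t-\tau)}\psi(t)\,dt$ on $[-\pi,\pi]$. So $B_z^\pm$ are bounded operators on $\F_q$, entire in $z$, and $\|B_z^\pm\|\le C/r_z$ for $\pm y\ge0$.

Let $G=(\cdot-\lambda_*)f_*$ with $0\ne f_*\in\F_q$. Define
$$
H_z^\pm=\frac{G-G(z)U_z^\pm}{\cdot-z}=f_*+(z-\lambda_*)B_z^\pm f_*\in\F_q.
$$
When the superscript of $U$, $B$ or $H$ is omitted, it is $+$ for $y\ge0$ and $-$ for $y<0$. At every zero $\lambda$ of $G$ we have $H_\lambda^\pm=G/(\cdot-\lambda)$. If the zero is simple, put $G_\lambda=H_\lambda/G'(\lambda)$.

If $\E(\Lambda)$ is complete, any two generating functions of $\Lambda$ are proportional. Indeed, divide both by $\zeta-\lambda$ for some $\lambda\in\Lambda$. A nontrivial linear combination of the quotients lies in $\F_q$ and vanishes on $\Lambda$, so it is zero.

For nonreal $z$ let $v_z\in L^1(\R)\cap L^q(\R)$ be the function with
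\begin{equation}\label{vz}
\hat v_z(\xi)=\frac{G(\xi)}{\xi-z}=\frac1r\cdot\frac{\xi-a+ir}{\xi-z}\cdot\hat s_{a,r}(\xi).
\end{equation}

\begin{Lem}\label{l4}
For nonreal $z$, the function $H_z$ is the transform of $v_z\mathbf 1_{[-\pi,\pi]}$. For all $z\in\C$,
$$
c\,r_z\|H_z\|\le m(x,r_z)\le3r_z\|H_z\|+r_z^{1/p}e^{-\pi|y|}|G(z)|.
$$
\end{Lem}

\begin{proof}
The function $U_z(\xi)/(\xi-z)$ is the transform of a function supported in $(-\infty,-\pi]$ if $y>0$, and in $[\pi,\infty)$ if $y<0$. This proves the first assertion. Together with \eqref{mult} and \eqref{vz}, it gives the left inequality for $|y|\ge1$. For $|y|<1$ use the identity $H_z^\pm=H_{z'}^\pm+(z-z')B_z^\pm H_{z'}^\pm$ with $z'=x\pm i$.

For the right inequality put $r=r_z$ and write
$$
\hat s_{x,r}(\xi)=r\,\frac{\xi-z}{\xi-x+ir}\,H_z(\xi)-iG(z)U_z(\xi)\,\hat g_{x,r}(\xi).
$$
Apply \eqref{mult} to the first term. In the second, $U_z\hat g_{x,r}$ is the transform of a translate of $g_{x,r}$ times a constant of modulus $e^{-\pi|y|}$, and $\|g_{x,r}\|_q\le r^{1/p}$.
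\end{proof}

\begin{Lem}\label{l5}
Assume condition $(c)$ of Theorem \ref{t1}. Then the zeros of $G$ are simple, and for some $\eta\in(0,\frac1{10}]$ the discs $D_\lambda=\{|z-\lambda|<\eta r_\lambda\}$, $\lambda\in\Lambda$, have disjoint closures. Moreover,
\begin{equation}\label{out}
m(x,r_z)\|e_z\|_p\le C|G(z)|,\qquad z\notin\bigcup D_\lambda,
\end{equation}
inequality \eqref{rev} holds, and $\E(\Lambda)$ is complete in $L^p$.
\end{Lem}

\begin{proof}
Divide \eqref{main} by $|z-\lambda|$ and let $z\to\lambda$. By Lemma \ref{l4} and \eqref{ez} we get $\|H_\lambda\|\|e_\lambda\|_p\le C|G'(\lambda)|$. So the zeros are simple and $\|G_\lambda\|\|e_\lambda\|_p\le C$. If $\pm\Im\lambda\ge0$, then by \eqref{ez} the function $G_\lambda(z)e^{\pm i\pi(z-\lambda)}$ is bounded by $C$ on the disc $|z-\lambda|\le r_\lambda/2$. It equals $1$ at $\lambda$ and vanishes at every other $\lambda'\in\Lambda$. The Schwarz lemma gives $|\lambda-\lambda'|\ge cr_\lambda$, so a suitable $\eta$ exists.

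If $z\notin D_\lambda$, then $r_z\le r_\lambda+|z-\lambda|\le(1+1/\eta)|z-\lambda|$. Hence $\delta(z)\ge c$ outside the discs, and \eqref{out} follows.

Let $b\in\R$ and $\rho\ge1$. A disc $D_\lambda$ containing $b+i\rho$ has radius at most $\eta(1+\rho)/(1-\eta)<\rho/2$. By connectedness, the disc $|z-b-i\rho|\le\rho/2$ therefore contains a point outside $\bigcup D_\lambda$. Inequality \eqref{out} at this point gives \eqref{rev}.

Finally, let $f\in\F_q$ vanish on $\Lambda$. The entire function $T=f/G$ satisfies $|T(z)|\le C\|f\|/m(x,r_z)$ outside the discs. By \eqref{mult},
\begin{equation}\label{mlow}
m(0,1)\le(2+|x|)\,m(x,r),\qquad x\in\R,\quad r\ge1.
\end{equation}
Thus $T(z)=O(1+|z|)$ outside the discs, and inside them too by the maximum principle. So $T$ is a polynomial. Choose $z_k\notin\bigcup D_\lambda$ with $|z_k-i2^k|\le2^{k-1}$. Lemma \ref{l1} gives $m(0,2^k)\to\infty$, whence $T(z_k)\to0$. Therefore $f=0$.
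\end{proof}

For $a\in\R$ and $k\ge0$ put
$$
\Gamma_k(a)=\{z:\ 2^k\le r_z<2^{k+1},\ |x-a|\le2r_z\}.
$$

\begin{Lem}\label{l6}
Assume condition $(c)$. For $f\in\F_q$ and $\phi\in L^p$ we have, uniformly in $a$,
$$
\sum_{k\ge0}\sup_{z\in\Gamma_k(a)}\Bigl(\frac{|f(z)|}{\|e_z\|_p}\Bigr)^q\le C\|f\|^q,\qquad
\sum_{k\ge0}\sup_{z\in\Gamma_k(a)}\Bigl(\frac{r_z|\langle\phi,H_z\rangle|}{m(x,r_z)}\Bigr)^p\le C\|\phi\|_p^p.
$$
\end{Lem}

\begin{proof}
If $f=\hat\psi$ and $z\in\Gamma_k(a)$, then
$$
\frac{|f(z)|}{\|e_z\|_p}\le C2^{k/p}\int_{-\pi}^\pi|\psi(t)|e^{-2^k(\pi-|t|)}\,dt.
$$
So the first estimate follows from \eqref{hardy}. In the second, the term $k=0$ is covered by Lemma \ref{l4}. For $k\ge1$ choose any $z_k\in\Gamma_k(a)$; then $|\Im z_k|\ge2^{k-1}$. By \eqref{mult} and \eqref{vz}, $2^kv_{z_k}=\mu_k*s_{a,2^k}$ with $\|\mu_k\|\le C$. By Lemma \ref{l4}, $\langle\phi,H_{z_k}\rangle=\int_{-\pi}^\pi\phi\,v_{z_k}dt$. Since $m(x,r_z)\asymp m(a,2^k)$ on $\Gamma_k(a)$, the required estimate is the dual form of Proposition \ref{p1}.
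\end{proof}

\subsection{Proof of Theorem \ref{t1}.}
The implication $(b)\Rightarrow(a)$ is trivial.

\medskip

\noindent$(a)\Rightarrow(c)$. Let $\{e_{\lambda_n}\}$ be a basis of $L^p$, and let $f_n\in\F_q$ be its coefficient functionals. They form a basis of $\F_q$, because $L^p$ is reflexive. Put $G=(\cdot-\lambda_1)f_1$. This function vanishes on $\Lambda$. If it had a zero $\lambda\notin\Lambda$, or a multiple zero $\lambda$, then the nonzero function $H_\lambda\in\F_q$ would vanish on $\Lambda$, contrary to completeness. Thus $G$ is a generating function with simple zeros, and $f_n=G_{\lambda_n}$.

For $z\notin\Lambda$ consider the operator
$$
R_zf=\frac{f-f(z)G/G(z)}{\cdot-z}=B_zf-f(z)\frac{H_z}{G(z)}
$$
on $\F_q$. Substitution gives $R_zG_\lambda=(\lambda-z)^{-1}G_\lambda$. By Lemma \ref{l3},
$$
\frac{\|H_z\|\,\|e_z\|_p}{|G(z)|}\le C\Bigl(\frac1{r_z}+\frac1{\dist(z,\Lambda)}\Bigr)\le\frac{C}{r_z\delta(z)}.
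$$
Now \eqref{ez} and the right inequality in Lemma \ref{l4} give \eqref{main}. For $z\in\Lambda$ both sides of \eqref{main} vanish.

\medskip

\noindent$(c)\Rightarrow(b)$. By Lemma \ref{l5} the system $\E(\Lambda)$ is complete, and $\{G_\lambda\}$ is biorthogonal to it. In particular, the discrete set $\Lambda$ is infinite. Enumerate it so that $|\lambda_n|$ does not decrease, and let $S=\{\lambda_1,\dots,\lambda_N\}$, $N\ge2$. It suffices to bound the partial sum operators uniformly, that is, to prove
\begin{equation}\label{goal}
\Bigl|\sum_{\lambda\in S}f(\lambda)\langle\phi,G_\lambda\rangle\Bigr|\le C\|f\|\,\|\phi\|_p,\qquad f\in\F_q,\quad\phi\in L^p,
\end{equation}
with $C$ independent of $N$. Put $R=|\lambda_N|$ and
$$
\Omega=\Bigl(\{|z|<R\}\cup\bigcup_{\lambda\in S}D_\lambda\Bigr)\setminus\bigcup_{\lambda\in\Lambda\setminus S}\overline{D_\lambda}.
$$
Then $\Omega\cap\Lambda=S$, and \eqref{out} holds on $\partial\Omega$. The set $\Omega$ differs from $\{|z|<R\}$ only within those closed discs $\overline{D_\lambda}$ that meet the circle $|z|=R$. Its boundary consists of arcs of this circle and of the boundaries of those discs.

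On the circle we have $||x|-R|\le|y|$. A disc $\overline{D_\lambda}$ containing $z$ has diameter at most $r_z/4$. Hence $||x|-R|\le2r_z$ on the circle and on all the discs that meet it. So $\partial\Omega$ is covered by the sets $\Gamma_k(R)$ and $\Gamma_k(-R)$, $k\ge0$. Each such set has diameter at most $C2^k$. The discs meeting it are disjoint and have radii comparable to $2^k$, so their number is bounded. Therefore
\begin{equation}\label{length}
\int_{\partial\Omega\cap\Gamma_k(\pm R)}\frac{|dz|}{r_z}\le C,\qquad k\ge0.
\end{equation}

The sum in \eqref{goal} is the sum of the residues of $f(z)\langle\phi,H_z^+\rangle/G(z)$ in $\Omega$. Also,
$$
(H_z^+-H_z^-)(\zeta)=G(z)\frac{2i\sin\pi(\zeta-z)}{\zeta-z},\qquad\langle\phi,H_z^+-H_z^-\rangle=iG(z)\hat\phi(-z).
$$
Use this on the lower part of $\partial\Omega$, and apply Cauchy's theorem to the entire function $f(z)\hat\phi(-z)$ on $\Omega\cap\{y<0\}$. We obtain
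$$
\sum_{\lambda\in S}f(\lambda)\langle\phi,G_\lambda\rangle=\frac1{2\pi}\int_{\Omega\cap\R}f(x)\hat\phi(-x)\,dx+\frac1{2\pi i}\int_{\partial\Omega}\frac{f(z)\langle\phi,H_z\rangle}{G(z)}\,dz.
$$
The set $\Omega\cap\R$ differs from $(-R,R)$ by a set of measure at most $8$. So the first integral is bounded by $C\|f\|\|\phi\|_p$, by M.~Riesz's theorem on the uniform boundedness of the Fourier multipliers $\mathbf 1_{(-R,R)}$ in $L^p(\R)$. By \eqref{out}, the second integral is at most
$$
C\int_{\partial\Omega}\frac{|f(z)|}{\|e_z\|_p}\cdot\frac{r_z|\langle\phi,H_z\rangle|}{m(x,r_z)}\cdot\frac{|dz|}{r_z}.
$$
Estimate \eqref{length}, H\"older's inequality for sums, and Lemma \ref{l6} bound this by $C\|f\|\|\phi\|_p$. This proves \eqref{goal} and the theorem. \qed

\medskip

For $p=2$ and real frequencies the criterion simplifies as follows.

\begin{Cor}\label{c1}
Let $\Lambda\subset\R$ and $p=2$. The conditions of Theorem \ref{t1} hold if and only if $\Lambda$ is separated and is the zero set of a real entire function $G$ of exponential type $\pi$, with simple zeros, which satisfies $\int_\R\frac{|G(t)|^2}{1+t^2}dt<\infty$ and \eqref{ainf}.
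\end{Cor}

\begin{proof}
Let $G$ be a real entire function of exponential type $\tau$, with only real zeros $\lambda$, for which the above integral is finite. The canonical factorizations of Nevanlinna and Hadamard (see \cite{Levin}) give
\begin{gather}
\exp P\bigl[\log|G|^2\bigr](z)=e^{-2\tau y}|G(z)|^2,\qquad y>0,\label{nev}\\
\frac{|G(x+iy)|^2}{|G(x+i)|^2}=\prod_\lambda\frac{(x-\lambda)^2+y^2}{(x-\lambda)^2+1}.\label{had}
\end{gather}
If $\tau\le\pi$, then $G$ is a generating function by the Paley--Wiener theorem, and Plancherel's theorem gives $m(x,y)^2=\frac y2P[|G|^2](z)$ for $y\ge1$. Also $\delta(z)\ge\frac12$ for $|y|\ge1$. So for $\tau=\pi$, inequality \eqref{ainf} is equivalent to \eqref{main} in the region $|y|\ge1$. If the zeros are simple and separated, \eqref{had} gives $|G(z)|\ge c\,\delta(z)|G(x+i)|$ for $|y|\le1$, and \eqref{main} extends to all $z$. This proves sufficiency.

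Conversely, assume $(c)$. By Lemma \ref{l5} the zeros are simple and separated, and $\E(\Lambda)$ is complete. The generating function $\overline{G(\bar z)}$ is then proportional to $G$, so we may take $G$ real. Since $G/(\cdot-\lambda)\in\F_2$, the integral is finite and $\tau\le\pi$. Inequalities \eqref{main} and \eqref{mlow} on the imaginary axis give $\tau=\pi$, and \eqref{ainf} follows.
\end{proof}

\section{Proof of Theorem \ref{t2} and Theorem \ref{t3}}

For any nonempty set $K\subset\R$ and $0<\beta<1$, the weight $\dist(t+i,K)^\beta$ has Poisson integrals comparable to $\dist(z,K)^\beta$ for $\Im z\ge1$. If $K$ is a Cantor-like set of dimension greater than $1-\beta$, this weight is not in $A_2$. We construct a generating function modelled on it. In this section the constants may depend on the parameters of the constructions.

\medskip

\noindent{\bf Proof of Theorem \ref{t2}.}
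Choose $\theta$ with $\frac12<\theta<\min\{1,2L\}$. Then choose $\gamma\in(\frac12,1)$ so close to $1$ that
$$
\beta:=\theta(2\gamma-1)\in(\tfrac12,1).
$$
Let $K$ be the set of nonnegative integers whose digits in base $4$ are all $0$ or $1$, and put $d(z)=\dist(z,K)$. Each interval $[l4^j,(l+1)4^j)$ with $l\in\Z$, $j\ge0$ contains either no points of $K$ or exactly $2^j$. Hence $\#(K\cap[k-R,k+R])\asymp\sqrt R$ for $k\in K$ and $R\ge1$. Using the principal branch, define
$$
M(z)=\sum_{k\in K}\bigl(-i(z-k)\bigr)^{-\gamma},\qquad\Im z\ge0,\quad z\notin K.
$$
All the terms lie in the sector $|\arg w|\le\pi\gamma/2$, whose opening is less than $\pi$. So $M$ takes values in this sector, and
\begin{equation}\label{M}
|M(z)|\asymp\sum_{k\in K}|z-k|^{-\gamma}\asymp d(z)^{1/2-\gamma},\qquad y\ge1.
\end{equation}
Put $v(t)=-\theta\arg M(t)$ for real $t\notin K$, and set
\begin{equation}\label{lambda}
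\lambda_n=n+\frac1\pi\int_n^{n+1}v(t)\,dt,\qquad n\in\Z.
\end{equation}
Then $|\lambda_n-n|\le\theta/2<\min\{L,\frac12\}$. In particular, $\Lambda=\{\lambda_n\}$ is separated. It is the zero set of the real entire function
$$
G(z)=(z-\lambda_0)\prod_{n\ge1}\Bigl(1-\frac z{\lambda_n}\Bigr)\Bigl(1-\frac z{\lambda_{-n}}\Bigr).
$$
For $y\ge1$ and $n\ne0$ we have
\begin{align*}
\log\Bigl|\frac{1-z/\lambda_n}{1-z/n}\Bigr|&=\log\Bigl|1+\frac{\lambda_n-n}{n-z}\Bigr|-\log\Bigl|1+\frac{\lambda_n-n}n\Bigr|\\
&=\frac1\pi\int_n^{n+1}v(t)\Re\Bigl(\frac1{t-z}-\frac t{1+t^2}\Bigr)dt+O\Bigl(\frac1{|n-z|^2}+\frac1{n^2}\Bigr).
\end{align*}
The errors have a uniformly bounded sum, and the index $n=0$ contributes $O(1)$. The function $-\theta\log M$ has bounded imaginary part with boundary values $v$. So the Schwarz formula gives
$$
\log\Bigl|\frac{G(z)}{\sin\pi z}\Bigr|=\frac1\pi\int_\R v(t)\Re\Bigl(\frac1{t-z}-\frac t{1+t^2}\Bigr)dt+O(1)=-\theta\log|M(z)|+O(1).
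$$
By \eqref{M},
\begin{equation}\label{Gsize}
|G(z)|^2\asymp e^{2\pi y}d(z)^\beta,\qquad y\ge1.
\end{equation}
The product defining $G$ shows that $|G(x+iy)|$ is an increasing function of $|y|$. Hence $G$ has exponential type $\pi$, and $|G(t)|^2\le Cd(t+i)^\beta\le C(1+|t|)^\beta$ on $\R$.

Let $y\ge1$. Since $y\le d(z)$, we have $d(t+i)\le2d(z)+|t-x|$. Since $\beta<1$, it follows that
$$
P\bigl[|G|^2\bigr](z)\le Cd(z)^\beta+Cy^\beta\le Cd(z)^\beta\le Ce^{-2\pi y}|G(z)|^2.
$$
In view of \eqref{nev}, this is \eqref{ainf}. By Corollary \ref{c1}, the system $\E(\Lambda)$ ordered by increasing $|\lambda|$ is a Schauder basis of $L^2$.

\medskip

Suppose it is a Riesz basis. Then so is the biorthogonal system $\{G_\lambda\}$ in $\F_2$. Let $K_j=K\cap[0,4^j)$ and
$$
f_j(z)=\sum_{n\in K_j}G'(\lambda_n)G_{\lambda_n}(z)=G(z)\sum_{n\in K_j}\frac1{z-\lambda_n}.
$$
For $n\in K$, estimate \eqref{Gsize} and the monotonicity in $|y|$ give $|G|\le C$ on the disc $|z-n|\le1$. Thus $|G'(\lambda_n)|\le C$, and so $\|f_j\|^2\le C2^j$.

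On the other hand, $K$ has no points in $(4^j/3,4^j)$. Let $j\ge2$ and $\frac124^j\le x\le\frac344^j$. Then $d(x+i)\ge4^j/6$, and $\Re(x+i-\lambda_n)^{-1}\ge c4^{-j}$ for each of the $2^j$ indices $n\in K_j$. Therefore $|f_j(x+i)|^2\ge c4^{j\beta}4^{-j}$ on this interval, and
$$
\|f_j\|^2\ge c\int_\R|f_j(x+i)|^2\,dx\ge c4^{j\beta}.
$$
Since $\beta>\frac12$, the two estimates are incompatible for large $j$. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{t3}.}
Let $\sigma_n=\pm1$ be the Rudin--Shapiro signs \cite{Rudin}. They satisfy $|\sum_{n=1}^N\sigma_ne^{int}|\le5\sqrt N$ for all $N\ge1$ and $t\in\R$. For a small $\eta>0$ put
$$
F(z)=\sum_{n\ge1}\frac{\sigma_n}{n^\alpha}\Bigl(\frac{\sin\frac\pi2(z-2n)}{\frac\pi2(z-2n)}\Bigr)^2,\qquad G(z)=\sin\pi z+\eta F(z).
$$
We have $|F(z)|\le C(1+|x|)^{-\alpha}e^{\pi|y|}$. Outside the discs $|z-n|<\frac14$, $n\in\Z$, we have $|\sin\pi z|\ge ce^{\pi|y|}$. By Rouch\'e's theorem, for small $\eta$ the function $G$ has exactly one zero $\lambda_n$ in each of these discs and no other zeros. The zeros are real by symmetry. The equation $\sin\pi\lambda_n=-\eta F(\lambda_n)$ gives $|\lambda_n-n|\le C\eta(1+|n|)^{-\alpha}$ with $C$ independent of $\eta$. Fix $\eta$ so that $C\eta\le\eps$.

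Since $G$ is bounded on $\R$ and $q<2$, we have $G/(\cdot-\lambda_0)\in\F_2\subset\F_q$. So $G$ is a generating function of $\Lambda=\{\lambda_n\}$. Suppose that some enumeration of $\E(\Lambda)$ is a basis of $L^p$. Then the generating function is unique up to a constant factor, and $G$ satisfies \eqref{main} by Theorem \ref{t1}. Taking $z=i(N-1)$, we get
\begin{equation}\label{up}
m(0,N)\le CN^{1/p},\qquad N\ge2.
\end{equation}

The function $s_{0,N}$ vanishes to the left of $-\pi$ and is a multiple of $e^{-Nt}$ to the right of $\pi$. Hence $\|s_{0,N}\|_1\le Cm(0,N)$. Since $G(2n)=\eta\sigma_nn^{-\alpha}$ for $n\ge1$, we have
$$
\int_\R s_{0,N}(t)\sum_{n=1}^N\sigma_ne^{2int}\,dt=\eta\sum_{n=1}^N\frac{Nn^{-\alpha}}{2n+iN}.
$$
The left-hand side has modulus at most $C\sqrt N\,m(0,N)$. The imaginary part of the right-hand side is at most $-\eta N^{1-\alpha}/5$. Thus $m(0,N)\ge cN^{1/2-\alpha}$. This contradicts \eqref{up}, because $\frac12-\alpha>\frac1p$. \qed

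\end{document}
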